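\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Homeo}{\mathrm{Homeo}^+(\RR)}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{There is no algorithm to detect slithering 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that it is undecidable whether a closed orientable 3-manifold has a co-oriented slithering over the circle, even among manifolds that have $\RR$-covered foliations.
\end{abstract}

\section{Introduction}

Slitherings were defined by Thurston \cite{Th}. They include fibrations over the circle, horizontal foliations of Seifert manifolds, and the stable foliations of skew $\RR$-covered Anosov flows. A 3-manifold slithers if its universal cover fibers over the circle and the deck transformations permute the fibers. The components of the fibers then define a foliation which is $\RR$-covered, meaning that its leaf space in the universal cover is a line. This foliation is also uniform: any two lifted leaves are a bounded distance apart. Calegari showed that an $\RR$-covered foliation need not be uniform \cite{C1}. In an atoroidal manifold both kinds of foliation have transverse pseudo-Anosov flows \cite{Th,C2,Fe}.

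Agol and Li \cite{AL} proved that one can decide whether a 3-manifold has an essential lamination, and whether it has a Reebless foliation. They asked whether the same holds for tight laminations, $\RR$-covered foliations, slitherings and pseudo-Anosov flows. There has been good reason to expect so. The classical decision problems for 3-manifolds are solvable \cite{AFW}, and fibering over the circle is in NP \cite{Ba}. Horizontal foliations of Seifert manifolds obey an explicit criterion \cite{EHN,JN,Na}, and a closed hyperbolic 3-manifold has only finitely many pseudo-Anosov flows \cite{GL}. We show in Theorem \ref{main} that for co-oriented slitherings the answer is no. From a Diophantine equation we construct a closed orientable 3-manifold which always has a co-oriented $\RR$-covered foliation, and which has a co-oriented slithering exactly when the equation has an integer solution. The manifolds are toroidal. The proof does not settle the question for hyperbolic manifolds, or for slitherings that are not co-orientable.

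A slithering gives each element of the fundamental group a translation number, which is invariant under conjugation. We use the translation numbers of the fibers of certain Seifert pieces as real variables. Other pieces of the manifold impose conditions on these variables. Some conditions are linear inequalities. The others compare the integer part of one ratio of variables with a second ratio, and this is enough to express both integrality and multiplication. The appearance of integer parts in such problems goes back to Eisenbud, Hirsch and Neumann \cite{EHN} and to Jankins and Neumann \cite{JN}; see also the ziggurats of \cite{CW,MZ}. In a Seifert piece all the ratios have the same denominator, the translation number of the fiber. The new ingredient here is a piece that compares ratios with independent denominators.

\section{Slitherings and regulating flows}

All 3-manifolds are orientable, and foliations are only required to be continuous.

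\medskip
\noindent{\bf Notation}\quad We write $R_x$ for translation of $\RR$ by $x$. For $L>0$, let $G_L\subset\Homeo$ be the centralizer of $Z=R_L$. The relation $f<g$ means that $f(x)<g(x)$ for all $x$. The \emph{displacement} of $f$ is the function $f-\id$, and the translation number of $f\in G_L$ is $\tau(f)=\lim f^n(0)/n$.

\medskip
We use the following standard facts \cite{Gh}. The function $\tau$ is continuous, monotone and conjugation invariant, and it is a homomorphism on each abelian subgroup. The displacement of $f$ is everywhere within $L$ of $\tau(f)$. Finally, $\tau(f)>0$ if and only if $f>\id$. Hence
\begin{equation}\label{mono}
\tau(f)>0\quad\Longrightarrow\quad \tau(fg)\geq\tau(g)\ \text{ and }\ \tau(gf)\geq\tau(g),
\end{equation}
and the opposite inequalities hold if $\tau(f)<0$.

\begin{definition}
A \emph{co-oriented slithering} of a closed 3-manifold $M$ is a fiber bundle $\widetilde M\to S^1$, with surfaces as fibers, such that each deck transformation is a bundle automorphism covering an orientation-preserving homeomorphism of $S^1$.
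\end{definition}

Lifting to $\RR$, this is the same as a representation $\rho\colon\pi_1M\to G_L$ together with a $\rho$-equivariant fiber bundle $F\colon\widetilde M\to\RR$. If $\rho$ is only required to take values in $\Homeo$, the fibers of $F$ define a co-oriented $\RR$-covered foliation.

\begin{lemma}\label{nonzero}
Suppose $M$ is closed and aspherical and $\pi_1M$ is not virtually solvable. For any co-oriented slithering of $M$ and any subgroup $A\cong\ZZ^2$ of $\pi_1M$, the homomorphism $\tau\circ\rho$ is nonzero on $A$.
\end{lemma}
\begin{proof}
Suppose it is zero. Then both generators of $A$ have fixed points, and their orbits are bounded. Iterating one generator on a fixed point of the other gives, in the limit, a common fixed point $y$. The fiber $F^{-1}(y)$ is a contractible surface on which $A$ acts freely and properly, hence cocompactly. So $A$ has finite index in the stabilizer of $y$, and the translates of $F^{-1}(y)$ are locally finite. The orbit of $y$ is therefore closed and discrete, so it is either a point or ordered like $\ZZ$. In both cases $\pi_1M$ is virtually solvable.
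\end{proof}

To construct slitherings we use flows.

\begin{definition}
Let $Y$ be a compact manifold and $\rho\colon\pi_1Y\to\Homeo$ a representation. A nonsingular flow $\phi$ tangent to $\partial Y$ \emph{regulates} $\rho$ if, for every continuous equivariant $F_0\colon\widetilde Y\to\RR$, we have $F_0(\phi_tp)\to\pm\infty$ as $t\to\pm\infty$, locally uniformly in $p$.
\end{definition}

If $\rho$ takes values in $G_L$, any two locally bounded functions that are equivariant up to bounded error differ by a bounded amount. So it is enough to check one such function. For example, the flow along an oriented Seifert fibration regulates $\rho$ if the fiber has positive translation number. So does a linear flow on a torus in a direction on which $\tau\circ\rho$ is positive.

The next lemma is a variant of Schwartzman's construction of cross-sections \cite{Sc}.

\begin{lemma}\label{straighten}
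If $M$ is closed and a flow $\phi$ regulates $\rho$, then there is a $\rho$-equivariant fiber bundle $F\colon\widetilde M\to\RR$.
\end{lemma}
\begin{proof}
The oriented $\RR$-bundle $(\widetilde M\times\RR)/\pi_1M$ over $M$ is trivial. So there is an invariant continuous function $\kappa(p,y)$ which, for each $p$, is an increasing homeomorphism in $y$. Let $\psi=\min(1,\max(0,\kappa))$ and put
\[
H(p,y)=\int_0^\infty\psi(\phi_tp,y)\,dt-\int_{-\infty}^0\bigl(1-\psi(\phi_tp,y)\bigr)\,dt .
\]
The sets $\kappa=0$ and $\kappa=1$ are graphs of equivariant functions. Since $\phi$ regulates $\rho$, the integrands vanish for large $|t|$, locally uniformly, and $0<\psi(\phi_tp,y)<1$ for some $t$. Thus $H$ is continuous and invariant, and it is an increasing homeomorphism in $y$. Also $H(\phi_tp,y)=H(p,y)-t$.

Define $F$ by $H(p,F(p))=0$. Then $F$ is continuous and equivariant, and it maps each orbit homeomorphically onto $\RR$. Its level sets are cross-sections of the flow, and $(p,y)\mapsto\phi_{H(p,y)}p$ is a trivialization $F^{-1}(0)\times\RR\to\widetilde M$.
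\end{proof}

Call a flow \emph{standard} if it is linear, with closed orbits, on each boundary torus.

\begin{lemma}\label{glue}
Let $M_0$ be a connected manifold obtained by gluing manifolds $Y_i$ along some of their boundary tori, and let $M$ be the double of $M_0$. Suppose each $Y_i$ has a representation in $G_L$ regulated by a standard flow. If the two representations of each gluing torus are conjugate in $\Homeo$, then $M$ has a co-oriented $\RR$-covered foliation. If they are conjugate in $G_L$, then $M$ has a co-oriented slithering.
\end{lemma}
\begin{proof}
By van Kampen's theorem, conjugates of the given representations fit together to a representation of $\pi_1M_0$, in $\Homeo$ or in $G_L$ respectively. Pull it back to $M$ by the folding map. On a gluing torus, the closed orbits from both sides act by homeomorphisms greater than $\id$. Insert a collar $T^2\times I$ and interpolate linearly between the two directions. Translation number is positive on every intermediate direction, so this flow is nonsingular and regulating. Each orbit in $M$ stays in one piece or one collar, so Lemma \ref{straighten} applies.
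\end{proof}

\begin{lemma}\label{horizontal}
Let $\Sigma$ be a compact surface. Let $Y$ be the exterior in $\Sigma\times S^1$ of finitely many disjoint simple closed curves, each lying in a level $\Sigma\times\{t\}$. Let $\theta\colon\pi_1Y\to\ZZ$ be induced by projection to $S^1$. Suppose $\rho_1\colon\pi_1Y\to G_L$ gives nonzero translation number to the level longitude of each curve. Then for all large integers $\Lambda$, the representation $\rho(g)=\rho_1(g)Z^{\Lambda\theta(g)}$ is regulated by a standard flow.
\end{lemma}
\begin{proof}
Let $t$ be the coordinate on $S^1=\RR/\ZZ$. Each curve $J$ has a neighborhood $J\times D^2$ in which $\partial_t$ is a constant vector field on $D^2$, and $Y$ is obtained by removing a smaller concentric tube. Choose the coordinate $r$ along $J$ in the direction of positive translation number. Take a smooth function $b\colon D^2\to[0,1]$ that vanishes exactly on the smaller disk and equals $1$ near $\partial D^2$. Use the vector field $b\,\partial_t+(1-b)\,\partial_r$ in these neighborhoods and $\partial_t$ elsewhere. Its flow is nonsingular and standard.

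An orbit segment has duration $\Delta t+\Delta r$, where $\Delta r$ is the total distance it travels along the curves. It crosses each neighborhood at most once per turn around $S^1$, and it moves in a straight line in $D^2$ while it does so. Let $F_1$ be continuous and $\rho_1$-equivariant. Along a part of the segment outside the neighborhoods, of duration at most $1$, the change in $F_1$ is bounded. Along a part inside one neighborhood, $F_1$ increases by at least a fixed positive multiple of the distance traveled along $J$, less a constant. So there are $c,C>0$, independent of $\Lambda$, with
\[
\Delta F_1\geq c\,\Delta r-C(\Delta t+1).
\]
The function $F_1+\Lambda Lt$ on $\widetilde Y$ is $\rho$-equivariant up to an error of $L$. It grows linearly along orbits when $\Lambda L>C$.
\end{proof}

\section{Assembling 3-manifolds}

We begin with a finite set of \emph{variables}, one of which is called $e$. A \emph{bound} is $0$ or an expression $\pm x$, where $x$ is a variable. We glue four kinds of pieces.

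\medskip
\noindent{\bf Hubs}\quad A \emph{hub} is the product of $S^1$ with a planar surface having at least three boundary components. At least one boundary torus of each hub is left unglued. Each variable $x$ has a hub, whose oriented fiber is also called $x$. To \emph{attach} a primitive class in a torus to $\pm x$, we glue the torus to an unused boundary component of the hub, sending the class to $x^{\pm1}$.

\medskip
\noindent{\bf Caps}\quad A \emph{cap} is the orientable $I$-bundle over the Klein bottle. Its group is $\langle k,\mu\mid k\mu k^{-1}=\mu^{-1}\rangle$ and its boundary group is $\langle k^2,\mu\rangle$. It has an oriented Seifert fibration with fiber $k^2$. To \emph{cap} a torus along a slope, we glue on a cap with $\mu$ sent to that slope. We always use one cap whose class $k^2$ is attached to $e$.

\medskip
\noindent{\bf Tests}\quad A \emph{test} is the product of $S^1$ with a four-holed sphere, whose boundary classes $X,\ep,e_1,e_2$ are oriented so that $X=\ep e_1e_2$. Both $e_1$ and $e_2$ are attached to $e$. In a test with bound $\pm x$, the class $X$ is attached to $\pm x$. In a test with bound $0$, its torus is glued to a cap, with $X=\mu$ and with the fiber of the test equal to $k^2$.

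To \emph{give a curve the upper bound} $\xi$, we glue its torus to a test with bound $\xi$, sending the curve to $\ep$. A \emph{lower bound} $\xi$ on a curve is an upper bound $-\xi$ on its inverse. The fiber of the hub of every variable other than $e$ is given the lower bound $e$.

\medskip
\noindent{\bf Bridges}\quad On a torus, take two parallel curves $K^-,K^+$ and two parallel curves $\delta_0,\delta_1$, with each $\delta_i$ crossing each $K^\pm$ once. Remove an open disk from each of the four squares to obtain a surface $\Sigma$. Let $N$ be the exterior of $K^\pm\times\{0\}$ in $\Sigma\times[-2,2]$, with boundary tori $T^\pm$. Let $u$ be the level longitude and $w$ the meridian of these tori.

The surface $\Sigma$ is a neighborhood of the union of the four curves. So $N$ deformation retracts to the union of $T^-$, $T^+$ and four arcs of $\delta_0\cup\delta_1$. Identify both tori with $\RR^2/\ZZ^2$, with $u=(1,0)$ and $w=(0,1)$, so that the arcs join corresponding vertices of the grid with vertex set $(\frac12\ZZ)^2$. The two rows of the grid are the two sides of $K^\pm$, and its two columns are the meridians that cross $\delta_0$ and $\delta_1$.

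A representation of $\pi_1N$ thus amounts to the following data. For $g\in\ZZ^2$, let $g^\pm$ be the image of $g\in\pi_1T^\pm$. For each vertex $v$ of the grid in $\RR^2$, the corresponding arc gives an element $a_v$, and
\[
a_{v+g}=a_v^g,\qquad\text{where } a^g:=g^+a\,(g^-)^{-1}.
\]
The two representations of $\ZZ^2$ and the four elements $a_{ij}=a_{(i/2,j/2)}$, for $i,j\in\{0,1\}$, can be chosen freely. The grid has eight edges up to translation:
\[
\begin{array}{ll}
\text{row }0:\ a_{00}\to a_{10}\to a_{00}^u,\qquad&
\text{column }0:\ a_{00}\to a_{01}\to a_{00}^w,\\[2pt]
\text{row }1:\ a_{01}\to a_{11}\to a_{01}^u,&
\text{column }1:\ a_{10}\to a_{11}\to a_{10}^w.
\end{array}
\]
To an edge $a\to a'$ we associate the element $a'a^{-1}$. It is the image of the loop that runs along the edge in one torus, crosses an arc, and returns along the edge in the other torus. These loops are freely homotopic to simple curves. For the four row edges these are the components of $\partial\Sigma$. For the four column edges they are the curves $\delta_i\times\{\pm1\}$, which pass over or under both of $K^\pm$.

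Remove tubes about the four curves $\delta_i\times\{\pm1\}$ from $N$, and double the result along $\Sigma\times\{\pm2\}$. We call the resulting manifold $Y$ a \emph{bridge}. It has the form considered in Lemma \ref{horizontal}. The mirror images of the six tubes give boundary tori that are left unglued. Each of the eight edge curves lies on its own boundary torus of $Y$. The part of $N$ between the levels $\pm\frac12$ is a copy of $N$ inside $Y$, and there is a folding map $Y\to N$. So the description above applies to any representation of $\pi_1Y$, and any representation of $\pi_1N$ pulls back to $\pi_1Y$.

In each row and column we choose one \emph{principal} edge. A bridge \emph{with bounds} $(\alpha_0,\alpha_1;\beta_0,\beta_1)$ has the following tests.
\begin{itemize}
\item The principal edges of row 0 and column 0 have lower bounds $\alpha_0$ and $\beta_0$. The other edge of each has lower bound $e$.
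\item The principal edges of row 1 and column 1 have upper bounds $\alpha_1$ and $\beta_1$. The other edge of each has upper bound $-e$.
\end{itemize}
For a row edge, the test is glued directly to the torus in $\partial\Sigma\times S^1$, matching the $S^1$ factors. For a column edge, we first attach the edge curve to the fiber of a new hub, and then test that fiber.

\begin{definition}
An \emph{assembly} is a manifold $M_0$ built from hubs, caps, tests and bridges as above, in which each torus $T^\pm$ of a bridge is capped, attached to a variable, or glued to such a torus of another bridge. We require that the bridges form chains without cycles. We write $M$ for the double of $M_0$.
\end{definition}

The gluings that do not involve hubs close up no cycles, and a gluing to a hub can be chosen with either orientation. So we may take $M$ to be orientable. All the pieces are irreducible and have incompressible boundary. Hence $M$ is Haken and all the gluing tori are incompressible. The group $\pi_1M$ contains a nonabelian free group, so Lemma \ref{nonzero} applies.

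\subsection*{What a slithering implies}

Suppose $M$ has a co-oriented slithering. In numerical statements we use the same symbol for a variable, or a class in a torus, and for its translation number.

In a cap, $\mu$ is conjugate to its inverse, so $\tau(\mu)=0$. By Lemma \ref{nonzero}, $\tau(k^2)\neq0$. In particular $e\neq0$, and after reversing $\RR$ if necessary, $e>0$. By \eqref{mono}, a curve $\ep$ with upper bound $\xi$ then satisfies $\tau(\ep)\leq\xi$, and similarly for lower bounds. In particular all the variables are positive.

\begin{lemma}\label{bridge}
In a bridge with bounds $(\alpha_0,\alpha_1;\beta_0,\beta_1)$ the following hold.
\begin{enumerate}
\item[\rm(a)] If $u^->0$ then $u^+\geq\alpha_0$. If $u^-<0$ then $u^+\leq\alpha_1$. If $u^+<0$ then $-u^-\geq\alpha_0$.
\item[\rm(b)] The same statements hold with $w$ and $\beta$ in place of $u$ and $\alpha$.
\item[\rm(c)] Suppose $\alpha_1=0$, $\beta_0=e$ and $w^->0$. If $n$ is a positive integer with $u^-<nw^-$, then $u^+\leq nw^+$.
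\end{enumerate}
\end{lemma}
\begin{proof}
For a vertex $v$, the element $U_v=u^+(a_vu^-a_v^{-1})^{-1}$ is the product of the two edges of the row through $v$. By \eqref{mono}, $\tau(U_v)\geq\alpha_0$ if $v$ is in row 0, and $\tau(U_v)\leq\alpha_1$ if $v$ is in row 1. Applying \eqref{mono} again gives (a). The columns give (b) in the same way, using $W_v=w^+(a_vw^-a_v^{-1})^{-1}$.

For (c), let $v$ be the vertex of row 1 and column 0. Replace $u^-$ and $w^-$ by their conjugates under $a_v$. Since $\tau(W_v)\geq e>0$, we have $w^+>w^-$ pointwise. Since $u^-$ and $w^-$ commute, the hypothesis gives $u^-<(w^-)^n$ pointwise. Therefore
\[
U_v=u^+(u^-)^{-1}>u^+(w^+)^{-n}.
\]
The left side has $\tau\leq0$. The right side has translation number $\tau(u^+)-n\tau(w^+)$, because $u^+$ and $w^+$ commute.
\end{proof}

\subsection*{Constructing a slithering}

\begin{definition}\label{model}
A \emph{model} for an assembly consists of a number $L>0$, a positive value for each variable other than $e$, and the following data for each bridge: actions of $\pi_1T^\pm$ by translations, with $u^\pm\neq0$, and smooth diffeomorphisms $a_{ij}\in G_L$. We require the following.
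\begin{enumerate}
\item[(i)] The actions agree on tori that are glued together. A capped slope acts trivially, and a class attached to $\pm x$ acts by $R_{\pm x}$.
\item[(ii)] Each column edge has nonzero translation number.
\item[(iii)] An edge $\ep$ with upper bound $\xi\neq0$ has $\tau(\ep)<\xi$, where the bound $-e$ means $\tau(\ep)<0$. An edge with upper bound $0$ has $\ep(p)<p$ for some $p$. The corresponding conditions hold for lower bounds.
\item[(iv)] The variables and the displacements of the edges are less than $L/4$ in absolute value.
\end{enumerate}
A \emph{weak model} is defined in the same way, except that different attachments to one variable may be given different positive values.
\end{definition}

\begin{lemma}\label{two}
Let $\eta>0$ with $\eta/L$ irrational. Let $f\in G_L$ be a smooth diffeomorphism with $f>R_{2\eta}$, and with $f(p)<p+L$ for some $p$. Then $f$ is a product of two conjugates of $R_\eta$ in $G_L$.
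\end{lemma}
\begin{proof}
Choose a path of diffeomorphisms $g_t\in G_L$ with $g_0=\id$, $g_1(p)=p$ and $g_1(p+\eta)>f(p)$. Let $e_1(t)=g_tR_\eta g_t^{-1}$ and $e_2(t)=e_1(t)^{-1}f$. Then $\tau(e_2(0))\geq\eta$. Also $e_2(1)$ moves $p$ to the left, so $\tau(e_2(1))\leq0$. Hence $\tau(e_2(t))=\eta$ for some $t$. By Denjoy's theorem \cite{De}, this smooth diffeomorphism is conjugate to $R_\eta$.
\end{proof}

\begin{proposition}\label{realize}
If an assembly has a model, then $M$ has a co-oriented slithering. If it has a weak model, then $M$ has a co-oriented $\RR$-covered foliation.
\end{proposition}
\begin{proof}
We verify the hypotheses of Lemma \ref{glue}. Give $e$ a small positive value $\eta$, with $\eta/L$ irrational, and let $\Lambda$ be a large odd integer.

\emph{Bridges.} Pull the given representation back from $N$ and apply Lemma \ref{horizontal}. This is possible by (ii) and because $u^\pm\neq0$. The actions of $T^\pm$ and of the edge curves are unchanged. The $S^1$ factor of $\partial\Sigma\times S^1$ acts by $Z^\Lambda$, and the meridians of the column curves act trivially.

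\emph{Tests.} Send the fiber to $Z^\Lambda$. We must solve $X=\ep e_1e_2$ with $e_1,e_2$ conjugate to $R_\eta$ and with $X$ in a suitable conjugacy class.

Suppose the bound is $\xi\neq0$. Conjugating $\ep$ by $\frac1n\sum_{j=0}^{n-1}\ep^j$ makes its displacement lie within $L/n$ of $\tau(\ep)$. Take $n$ large and $X=R_\xi$. By (iii) and (iv), Lemma \ref{two} applies to $\ep^{-1}X$ when $\eta$ is small. This includes the case $\xi=-\eta$, and the tests on the variables.

Suppose the bound is $0$. Then $\ep<\id$ on some interval. Take a smooth diffeomorphism slightly greater than $\max(\ep,\id)$ and push it just below the diagonal on a subinterval. We obtain $X>\ep$ in $G_L$ with exactly two fixed points per period, one attracting and one repelling. Again Lemma \ref{two} applies to $\ep^{-1}X$ for small $\eta$. The element $X$ is conjugate in $G_L$ to the time-one map $\mu_0$ of the vector field $\sin(2\pi x/L)\,\partial_x$. On the adjacent cap, put $\mu=\mu_0$ and $k=R_{\Lambda L/2}$. This is a representation because $\Lambda$ is odd, and it has $k^2=Z^\Lambda$.

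\emph{Other caps.} Let $\mu$ act trivially and let $k$ be a translation. It is $R_{\eta/2}$ for the cap attached to $e$. Otherwise it is half of the required translation $k^2$, which is nonzero because $u^\pm\neq0$.

\emph{Hubs.} For the hub of a variable $x$, send the fiber to $R_x$. Each torus glued to this hub acts, up to conjugacy in $G_L$, by translations. Assign these translations to the boundary curves of the base, and use an unglued boundary curve to make their product trivial. The hub of a column edge $\ep$ is treated in the same way, using the abelian group generated by $\ep$ and $Z^\Lambda$.

Every Seifert piece now has a fiber with nonzero translation number, so it has a regulating standard flow. Lemma \ref{glue} gives a slithering.

For a weak model, let the fiber of each variable other than $e$ act by $R_1$. A linear rescaling of $\RR$ then matches the action on each attached torus. These conjugacies lie in $\Homeo$, and Lemma \ref{glue} gives an $\RR$-covered foliation.
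\end{proof}

\section{Three bridges}

We use three choices of bounds. In each of the following lemmas, to \emph{realize} a bridge means to find, for all sufficiently large $L$, elements $a_{ij}$ satisfying (ii) and (iii) of Definition \ref{model}, such that the displacements of the edges are bounded independently of $L$. Here $u^\pm$ and $w^\pm$ are real numbers, so that
\[
a^u(x)=a(x-u^-)+u^+,\qquad a^w(x)=a(x-w^-)+w^+ .
\]
The values taken by the displacement of an edge $a\to a'$ are the values of $a'-a$.

In the first two lemmas $u^-=s$ and $w^-=-2s$ for a small $s>0$. We put $D=u^+-s$ and fix a smooth, compactly supported $f\colon\RR\to[-1,0]$ with
\[
f(-s)=-1,\qquad f(0)=0,\qquad f'>-\frac1{2u^+}.
\]
For large $L$ we extend $f$ periodically. Then $\id+mf$ is a diffeomorphism in $G_L$ for $0\leq m\leq2u^+$. We also use the following observation. Suppose the displacement of an element lies between two positive constants and equals $c$ outside one interval in each period. If these constants and the length of the interval are independent of $L$, then its translation number tends to $c$ as $L\to\infty$.

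\begin{lemma}\label{typeI}
A \emph{scaling bridge} has bounds $(\alpha,0;-\alpha,\beta)$. Its principal edges are the first edge of column 0 and the second edges of the other three lines. It can be realized if $u^+>\alpha>0$ and $0<w^+<\beta$, provided $s$ is small.
\end{lemma}
\begin{proof}
Take $s$ so small that $D>\alpha$ and $w^++2s<\beta$. Choose a small $\sigma>0$, and numbers $m<D-\sigma$ and $m'>D+\sigma$ close to $D$, with $m'-m+\sigma<\alpha$. Put
\[
a=\id+mf,\qquad b=\id+m'f-\sigma,
\]
\[
a_{00}=a,\qquad a_{10}=a+\sigma,\qquad a_{01}=b,\qquad a_{11}=b-\sigma .
\]

In row 0 the first edge is positive. The second has displacement at least $D-m-\sigma>0$, and equal to $D-\sigma>\alpha$ away from a bounded interval. In row 1 the first edge is negative. For the second, $a_{01}^u(0)-a_{11}(0)=D-m'+\sigma<0$.

In column 0 the first edge has displacement in $[-(m'-m+\sigma),-\sigma]$, so its translation number lies in $(-\alpha,0)$. The second is positive because $a^w>a>b$. In column 1 the first edge is negative. The second has displacement at least $w^+$, and equal to $w^++2s+3\sigma<\beta$ away from a bounded interval. All the conditions hold for large $L$.
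\end{proof}

\begin{lemma}\label{typeII}
A \emph{corner bridge} has bounds $(\alpha,z;\gamma,\beta)$, which are all positive. Its principal edges are the first edge of row 0 and the second edges of the other three lines. It can be realized if $u^+>\alpha$ and $u^++\gamma<w^+<\beta$, provided $s$ is small.
\end{lemma}
\begin{proof}
Take $s$ as in the previous proof. For small $\sigma>0$ put
\[
b=\id+\sigma+(D-3\sigma)(1+f),
\]
\[
a_{00}=\id,\qquad a_{10}=\id+D-\sigma,\qquad a_{01}=b+\sigma,\qquad a_{11}=b .
\]
Note that $\id+\sigma\leq b\leq\id+D-2\sigma$.

The edges of row 0 are translations by $D-\sigma>\alpha$ and by $\sigma$. In column 0 the first edge is positive, and the second has displacement greater than $w^+-u^+>\gamma$. In column 1 the first edge is negative. The second has displacement at least $w^+$, and equal to $w^++2s+\sigma$ away from a bounded interval. So its translation number is less than $\beta$ for large $L$, uniformly in small $\sigma$.

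Now fix $L$. The first edge of row 1 is negative. At $\sigma=0$ the second edge has a fixed point, since $b^u(0)=b(-s)+u^+=D=b(0)$. By continuity, its translation number is less than $z$ when $\sigma$ is small enough.
\end{proof}

\begin{lemma}\label{typeIII}
A \emph{comparison bridge} has bounds $(0,0;e,\beta)$, and all of its second edges are principal. It can be realized if $0<w^-<w^+<\beta$ and there is a positive integer $n$ with $nw^-<u^-$ and $0<u^+<(n+1)w^+$.
\end{lemma}
\begin{proof}
Choose points $p_0<\dots<p_n$ with consecutive distances greater than $w^-$ and with $p_n-p_0<u^-$. We define $a\in G_L$ by its derivative. At each $p_i$ the derivative has a narrow peak whose integral is slightly less than $w^+$, so that the peaks have total integral greater than $u^+$. It is very small on the rest of $[p_0-2u^-,p_n+2u^-]$. On the remainder of the period it is at most $1+o(1)$ as $L\to\infty$.

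Every interval of length $w^-$ has image under $a$ of length less than $w^+$, so $0<a^w-a<w^+$. One interval of length $u^-$ has image longer than $u^+$, and another has image shorter than $u^+$. So $a^u-a$ takes both signs. For small $\sigma>0$, all the conditions hold with $a_{00}=a_{11}=a$ and $a_{10}=a_{01}=a+\sigma$.
\end{proof}

\section{Imposing inequalities}

\begin{definition}
A \emph{system} consists of finitely many positive real variables, finitely many homogeneous linear inequalities $\ell\leq0$ with rational coefficients, and finitely many \emph{floor conditions}
\[
\frac{y'}{x'}\leq\Bigl\lfloor\frac yx\Bigr\rfloor+3
\]
in the variables. With each floor condition, the system must contain the inequalities $100x\leq y$ and $100x'\leq y'$. A solution is \emph{strict} if all the linear inequalities are strict and, for each floor condition,
\[
x<x'\qquad\text{and}\qquad \frac{y'}{x'}<\Bigl\lceil\frac yx\Bigr\rceil+2 .
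\]
\end{definition}

\begin{theorem}\label{system}
From a system one can compute a triangulated closed orientable 3-manifold $M$ with these properties.
\begin{enumerate}
\item If $M$ has a co-oriented slithering, then the system has a solution.
\item If the system has a strict solution, then $M$ has a co-oriented slithering.
\item $M$ has a co-oriented $\RR$-covered foliation.
\end{enumerate}
\end{theorem}
\begin{proof}
We build an assembly with a hub for each variable of the system, for $e$, and for some auxiliary variables. For each condition we add chains of bridges. We check that a slithering forces the condition, and that a strict solution gives the data of a model on these chains. In every scaling bridge and corner bridge, the torus $T^-$ is capped along $w+2u$. In a slithering, Lemma \ref{nonzero} then gives $w^-=-2u^-\neq0$.

\medskip
\noindent{\bf Step 1}\quad We impose $\lambda\alpha\leq\beta$, for variables $\alpha,\beta$ and a positive rational $\lambda$. Use a scaling bridge, and cap $T^+$ along the primitive multiple of $w-\lambda u$. In a slithering, $w^+=\lambda u^+\neq0$.

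Suppose $u^-<0$. By Lemma \ref{bridge}(a) we have $u^+\leq0$, so $u^+$ and $w^+$ are both negative. Parts (a) and (b) then give $-u^-\geq\alpha$ and $w^-\leq\alpha$. This contradicts $w^-=-2u^-$. Hence $u^->0$ and $w^-<0$. It follows that $u^+\geq\alpha$ and $w^+\leq\beta$, so $\lambda\alpha\leq\beta$.

Conversely, if $\lambda\alpha<\beta$, apply Lemma \ref{typeI} with $u^+$ slightly greater than $\alpha$.

\medskip
\noindent{\bf Step 2}\quad In a corner bridge with bounds $(\alpha,z;\gamma,\beta)$, Lemma \ref{bridge} leaves two cases, according to the sign of $u^-$:
\[
\text{\emph{good}: } u^+\geq\alpha,\ w^+\leq\beta;\qquad\qquad
\text{\emph{bad}: } u^+\leq z,\ w^+\geq\gamma .
\]
We use this to impose a linear inequality. After clearing denominators and repeating variables, we may write it as $\sum_{i=1}^r\pm x_i\leq0$. Introduce new variables $S_0,\dots,S_r$, $\alpha_1,\dots,\alpha_r$, $\gamma$ and $z$. By Step 1, impose
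\[
100r\,x_i\leq S_0,\qquad 100z\leq S_0,\qquad S_0\leq4\gamma,\qquad S_{i-1}\leq2\alpha_i,\qquad S_r\leq S_0 .
\]
For each $i$ add a corner bridge with bounds $(\alpha_i,z;\gamma,S_i)$, and attach the class $w-2u$ of its torus $T^+$ to $\pm x_i$.

In the bad case we would have $\pm x_i\geq\gamma-2z>S_0/5$, which is false. So each of these bridges is good, and $\pm x_i\leq S_i-2\alpha_i\leq S_i-S_{i-1}$. Summing over $i$ gives the inequality.

Conversely, suppose the inequality is strict. Take $S_0$ large, $z$ small, and $\gamma$ slightly greater than $S_0/4$. Take each $S_i$ slightly greater than $S_{i-1}\pm x_i$, so that $S_r<S_0$. Choose $\alpha_i<u^+$, both slightly greater than $S_{i-1}/2$, and put $w^+=2u^+\pm x_i<S_i$. Then $w^+-u^+$ is close to $S_0/2$, so Lemma \ref{typeII} applies.

\medskip
\noindent{\bf Step 3}\quad We impose a floor condition. Introduce new variables $\beta,\beta',\gamma,\gamma',z,d$. By Step 2, impose
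\begin{gather*}
\beta\leq2y-x,\qquad \beta'\leq2y'+x',\qquad y\leq2\gamma,\qquad y'\leq2\gamma',\\
100z\leq y,\qquad 100z\leq y',\qquad 10d\leq y' .
\end{gather*}
Take a comparison bridge with bounds $(0,0;e,d)$. Write $(h_1,c_1)$ for the basis $(u,w)$ of its torus $T^-$, and $(h_2,c_2)$ for that of its torus $T^+$. Glue these two tori to the tori $T^+$ of two corner bridges, as follows.
\begin{itemize}
\item The first has bounds $(y,z;\gamma,\beta)$, and its basis is $u_1=h_1-c_1$, $w_1=2h_1-3c_1$. Thus $c_1=2u_1-w_1$ and $h_1=u_1+c_1$.
\item The second has bounds $(y',z;\gamma',\beta')$, and its basis is $u_2=h_2+c_2$, $w_2=2h_2+3c_2$. Thus $c_2=w_2-2u_2$ and $h_2=u_2-c_2$.
\end{itemize}

In a slithering, the cases of Step 2 have the following consequences.
\[
\begin{array}{lll}
\text{first bridge good:}& c_1\geq(x/y)\,u_1>0,& h_1>0;\\[2pt]
\text{first bridge bad:}& c_1\leq2z-\gamma<0,& h_1\leq3z-\gamma<0;\\[2pt]
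\text{second bridge good:}& c_2\leq(x'/y')\,u_2,& h_2\geq(1-x'/y')\,u_2>0;\\[2pt]
\text{second bridge bad:}& c_2\geq\gamma'-2z>d,\quad& h_2\leq3z-\gamma'<0.
\end{array}
\]
Apply Lemma \ref{bridge} to the comparison bridge. By (a), $h_1$ and $h_2$ cannot have opposite signs, so the two corner bridges are both good or both bad. By (b), $c_1<0$ implies $c_2\leq d$, so they are not both bad.

Hence both are good, and $h_1/c_1\leq y/x+1<n$, where $n=\lfloor y/x\rfloor+2$. Part (c) gives $h_2\leq nc_2$. Therefore
\[
u_2\leq(n+1)c_2\leq(n+1)(x'/y')\,u_2 .
\]
Since $u_2>0$, this gives $y'/x'\leq n+1$, which is the floor condition.

Conversely, suppose we have a strict solution. Choose the new variables to satisfy their inequalities strictly, with $\beta,\beta',\gamma,\gamma',d$ close to equality. Take $u_1$ and $u_2$ slightly greater than $y$ and $y'$. Take $w_1$ and $w_2$ slightly less than $\beta$ and $\beta'$. Lemma \ref{typeII} applies to both corner bridges. The numbers $c_1$ and $c_2$ are close to $x$ and $x'$, so $0<c_1<c_2<d$. The ratios $h_1/c_1$ and $h_2/c_2$ are close to $y/x+1$ and $y'/x'-1$. So for $n=\lceil y/x\rceil$ we have $h_1/c_1>n$ and $0<h_2/c_2<n+1$, and Lemma \ref{typeIII} applies to the comparison bridge.

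\medskip
This completes the assembly, and its double $M$ can be triangulated effectively. We have proved (1). Taking one large $L$ for all the bridges, a strict solution gives a model, so (2) follows from Proposition \ref{realize}. Finally, each chain of bridges can be realized for some positive values of the variables attached to it. So the assembly always has a weak model, which gives (3).
\end{proof}

\section{Diophantine equations}

\begin{theorem}\label{main}
From a polynomial with integer coefficients one can compute a triangulated closed orientable 3-manifold which has a co-oriented $\RR$-covered foliation, and which has a co-oriented slithering if and only if the polynomial has an integer zero. Consequently there is no algorithm to decide whether a closed orientable 3-manifold has a co-oriented slithering, even among manifolds with co-oriented $\RR$-covered foliations.
\end{theorem}
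\begin{proof}
The last sentence follows from the first by the unsolvability of Hilbert's tenth problem \cite{Ma}. By adding unknowns, we may replace the polynomial equation by finitely many equations in integers $v_1,\dots,v_m$. These consist of $v_1=1$ and equations of the forms $v_i+v_j=v_k$ and $v_iv_j=v_k$. By Theorem \ref{system}, it is enough to write down a system such that any solution of it yields an integer solution, and any integer solution yields a strict solution.

It is convenient to allow linear forms $A,B,A',B'$ in a floor condition $A'/B'\leq\lfloor A/B\rfloor+3$. This is shorthand for a floor condition on four new variables, together with
\[
y\leq A,\qquad x\geq B,\qquad y'\geq3A',\qquad x'\leq3B' .
\]
Any solution then satisfies the stated condition, provided $B>0$. The new variables can be given strict values whenever the four forms are positive and
\[
100B<A,\qquad 100B'<A',\qquad B<3B',\qquad A'/B'<\lceil A/B\rceil+2 .
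\]
We write $A/B\approx A'/B'$ for this condition together with the one obtained by exchanging the two fractions. It implies $|A/B-A'/B'|\leq3$.

The main variables are $Y_0,\dots,Y_m$, a unit $x$, an error $t$, and $t_j,P_{ij}$ for $1\leq i,j\leq m$. Define the linear forms
\[
D_i=Y_i-Y_0,\qquad Q_{ij}=P_{ij}-Y_i-Y_j+Y_0 .
\]
The conditions are as follows.
\begin{enumerate}
\item $100t\leq x$, \ $100x\leq Y_0$, \ $|D_i|\leq Y_0/10$ \ and \ $t_j\leq2t$.
\item $(Y_i+3x-t)/x\leq\lfloor Y_i/x\rfloor+3$ for $0\leq i\leq m$.
\item $Y_j/t_j\approx Y_0/t$ \ and \ $P_{ij}/t_j\approx Y_i/t$.
\item $|D_1-x|\leq x/2$ \ and \ $Q_{11}\geq100t$.
\item $|D_i+D_j-D_k|\leq x/2$ for each equation $v_i+v_j=v_k$.
\item $|Q_{ij}-Q_{k1}|\leq t$ for each equation $v_iv_j=v_k$.
\end{enumerate}

Suppose we have a solution, and put $v_i=\lfloor Y_i/x\rfloor-\lfloor Y_0/x\rfloor$. By (2), the fractional part of each $Y_i/x$ is at most $t/x$. Hence $|D_i-v_ix|\leq t$. Conditions (4) and (5) now give $v_1=1$ and all the equations $v_i+v_j=v_k$.

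By (3), we have $|t_j/t-Y_j/Y_0|\leq3t_j/Y_0$ and $|P_{ij}-Y_it_j/t|\leq3t_j$. With (1) this gives $|P_{ij}-Y_iY_j/Y_0|\leq13t$, that is, $|Q_{ij}-D_iD_j/Y_0|\leq13t$. Also $|D_iD_j-v_iv_jx^2|\leq tY_0$ by (1). Therefore
\[
\bigl|Q_{ij}-v_iv_j\,x^2/Y_0\bigr|\leq14t .
\]
Condition (4) gives $x^2/Y_0\geq86t$, and condition (6) gives $|v_iv_j-v_k|\,x^2/Y_0\leq29t$. So $v_iv_j=v_k$.

Conversely, suppose $v_1,\dots,v_m$ is an integer solution, and put $v_0=0$. Take a large integer $n$, and let
\[
x=1,\quad t=\frac1{200n},\quad Y_i=n+v_i+\frac t2,\quad t_j=\frac{tY_j}{Y_0},\quad P_{ij}=\frac{Y_iY_j}{Y_0}.
\]
Then $D_i=v_i$ and $Q_{ij}=v_iv_j/Y_0$, so all the linear inequalities are strict. In (3) the two fractions are equal. In (2) we have $Y_i+3-t<n+v_i+3=\lceil Y_i\rceil+2$. Thus these values extend to a strict solution.
\end{proof}

\begin{remark}
By \cite{Ma}, one can write down a polynomial that has an integer zero if and only if ZFC is inconsistent. So if ZFC is consistent, there is an explicit closed 3-manifold that has no co-oriented slithering, although ZFC cannot prove this.
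\end{remark}

\section{Conclusion}

The manifolds of Theorem \ref{main} are Haken and have $\RR$-covered foliations, so the algorithms of \cite{AL} answer yes on all of them. The undecidable part of the problem is the choice of a single scale of translation for all the pieces at once. Our argument uses incompressible tori in an essential way, since they supply the commuting pairs in Lemma \ref{bridge}(c).

\medskip
\noindent{\bf Question}\quad Is there an algorithm to decide whether a closed hyperbolic 3-manifold slithers?

\medskip
Some further questions remain.
\begin{enumerate}
\item Is the problem still undecidable if the slithering need not be co-orientable? An orientation-reversing holonomy can change the signs of the variables in a test, so our proof does not cover this case.
\item Is the problem decidable for graph manifolds, where no bridges are available?
\item Is the set of closed 3-manifolds with a co-oriented slithering recursively enumerable?
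\item Can one decide whether a 3-manifold has an $\RR$-covered foliation, or a tight lamination? These parts of the question in \cite{AL} are not settled here.
\end{enumerate}

\end{document}
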